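# The operator product expansion converges in Lorentzian curved spacetime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the operator product expansion of $\lambda\phi^4$ theory converges, at each order of perturbation theory, on any real analytic, globally hyperbolic spacetime of dimension four. The result holds for products of any number of composite fields, in every state whose $n$-point functions satisfy the analytic microlocal spectrum condition. At spacelike separations, the expansion in powers of the distance and its logarithm converges absolutely. In a suitable basis of composite fields, the sum over fields also converges as a distribution at all separations, including null and timelike ones. For analytic spacetimes and states, this confirms an expectation of Hollands and Wald. The proof uses no symmetry and no Wick rotation.

## 1. The nature of the operator product expansion in curved spacetime

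The operator product expansion (OPE) [2, 3] expresses a product of quantum fields near a point $o$ in terms of fields at $o$,
$$
\Phi_1(x_1)\cdots\Phi_n(x_n)\sim\sum_C\mathcal C^C(x_1,\dots,x_n)\,\mathcal O_C(o). \tag{1}
$$
Its coefficients do not depend on the state. This makes it valuable in curved spacetime, where there is no preferred state. If (1) is only asymptotic, however, it misses everything that vanishes faster than all powers of the distance. If it converges, then the coefficients and the expectation values at one point determine the correlation functions nearby.

In their review [1], Hollands and Wald construct interacting fields perturbatively on globally hyperbolic spacetimes. For these fields, Hollands [4] proved that (1) holds asymptotically in every Hadamard state. Convergence is known in conformal theories [5]. It is also known at each perturbative order in flat Euclidean $\phi^4$ theory, by work of Hollands and Kopper [6] in the massive case and of Holland, Hollands and Kopper [7] in the massless case. Section 4.1 of [1] states the expectation that the OPE also converges at spacelike separations on Lorentzian curved spacetimes. Later work has given recursion relations for the coefficients in curved space [8, 9] and computed curvature corrections to them [10]. We are not aware of a published proof of convergence in this setting.

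Some analyticity must be assumed. Take a smooth solution of the free field equation that vanishes to infinite order at $o$, but not in any neighborhood of $o$. Shifting a Hadamard state by this solution changes $\omega(\phi(x))$ and changes no expectation value at $o$. Thus (1) cannot be an equality in all Hadamard states. We shall assume that the metric is analytic, and that the $n$-point functions of the basic interacting field satisfy the analytic microlocal spectrum condition of Strohmaier, Verch and Wollenberg [16]. We then prove convergence at spacelike points, and also as a distribution at all separations.

The Euclidean proofs use momentum space and the vacuum, neither of which is available here. The Lorentzian construction has its own difficulty: the interaction must be switched on by a cutoff function, and this function cannot be analytic. We use the fact that local relations between interacting fields do not depend on the cutoff [11]. To estimate the remainder at dimension $N$, we choose a cutoff whose first $O(N)$ derivatives obey analytic bounds. Shrinking the cutoff towards $o$ then gives a differential equation for the state, with a regular singularity at zero scale. We solve it with bounds that grow only exponentially in $N$.

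Several ingredients come from earlier work. Shrinking the interaction region, and extracting coefficients with dual functionals, are ideas from [4]. The $N$-dependent cutoffs are those of Ehrenpreis and Hörmander [20]. The deduction of regularity from symmetry and a one-sided wave front set is familiar from the theory of Hadamard states [16, 18, 19].

In section 2 we describe the setting and state the theorem, which we prove in section 3. In section 4 we check that its hypothesis on the state can be met near any point. Section 5 lists open issues. Three lemmas of general analysis are proved in the appendix.

## 2. Interacting fields and analytic states

### 2.1 Time-ordered products and interacting fields

Let $(\mathscr M,g)$ be real analytic, globally hyperbolic and four-dimensional. Fix a point $o$ and Riemann normal coordinates at $o$, with $\partial_0$ future directed. Let $B_r$ be the Euclidean coordinate ball of radius $r$, and let $\Sigma=\{x^0=0\}$. We work in the interior $\mathscr D$ of the domain of dependence of a small ball in $\Sigma$. We take $\mathscr D$ so small that all causal vectors satisfy $|v|\le2|v^0|$, and that the Hadamard series of $\Box_g-m^2$ converges on $\mathscr D\times\mathscr D$ to a parametrix $H$.

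Let $V^\pm$ be the cones of non-zero future and past directed causal covectors, and let $\bar V^\pm=V^\pm\cup\{0\}$. The analytic wave front set $\mathrm{WF}_A(H)$ consists of pairs of null covectors in $V^+\times V^-$. By a theorem of Gérard and Wrochna [18], $\mathscr D$ carries a quasi-free state whose two-point function $\Omega$ has the same property. The difference $\Omega-H$ is symmetric, and hence analytic.

Colons denote normal ordering with respect to $H$. Smeared normal products are multiplied by Wick's theorem, with $H$ as the contraction. Imposing the free field equation gives the algebra $\mathscr W$ of [1, §3.1]. A *monomial* $\Phi$ is a product of symmetrized covariant derivatives of $\phi$, with lower indices. Its dimension $[\Phi]$ is the number of factors $\phi$ plus the number of derivatives. Time-ordered products are given by the local Wick expansion
$$
T\big(\Phi_1(x_1)\otimes\cdots\otimes\Phi_n(x_n)\big)=\sum t[\Phi_1',\dots,\Phi_n'](x_1,\dots,x_n)\,:\!\Phi_1''(x_1)\cdots\Phi_n''(x_n)\!:\,,
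$$
summed over the splittings $\Phi_i=\Phi_i'\Phi_i''$. We allow any renormalization scheme with the following standard properties.

**(T1)** The products are symmetric and unitary, and they factorize causally. These identities hold for the distributions $t$, that is, before the field equation is imposed.

**(T2)** Each $t$ is local and covariant. If its arguments contain $p$ factors of $\phi$, then $\mu^p\,t[\mu^2g,m^2/\mu^2]$ is a polynomial in $\log\mu$, of degree bounded in terms of the arguments. The same holds for $H$, with $p=2$.

**(T3)** Let the metric and $m^2$ depend analytically on a parameter $\epsilon$, with dual variable $\rho$. Every covector $(\rho,\eta)$ in $\mathrm{WF}_A(t)$ has $\eta\in\Gamma_T$. Every covector $(\rho,\eta)$ in $\mathrm{WF}_A(H)$ has $\eta\in V^+\times V^-$.

Such schemes are constructed in [12, 13]; see [14, 15] for derivatives and masses. Here $\Gamma_T$ is the usual cone of Feynman graphs. Its elements $\eta=(\eta_1,\dots,\eta_n)\ne0$ are sums of momenta carried by null segments between the points. A segment between distinct points contributes an element of one cone at its earlier end, and of the opposite cone at its later end, with the same convention for all segments. A segment between coincident points contributes two opposite covectors.

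We need only the following consequence:
$$
\eta\in\Gamma_T\ \text{ and }\ \eta_i\in\bar V^\pm\text{ for all }i\ne i_0\quad\Longrightarrow\quad\eta_{i_0}\in V^\mp. \tag{2}
$$
To see this, add up the covectors over each group of coincident points. If some segment between distinct points carries momentum, then the earliest and latest end points give sums in opposite cones. The sum lying in $V^\mp$ must contain $\eta_{i_0}$, and (2) follows. Otherwise all the sums vanish, and (2) follows from $\eta\neq0$. Anti-time-ordered products have coefficients $\bar t$, so they also satisfy (2).

For a coupling function $G\in C_0^\infty(\mathscr D)$, set
$$
S(G)=T\big(e_\otimes^{\,i\lambda\int G\phi^4}\big),\qquad \Phi_G(x)=S(G)^{-1}\,T\big(\Phi(x)\otimes e_\otimes^{\,i\lambda\int G\phi^4}\big).
$$
Causal factorization has three well-known consequences [11]:

1. The field $\Phi_G(x)$ depends only on $G$ and $\phi$ in $J^-(x)$.
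2. Fields with the same $G$ commute at spacelike separation.
3. If the support of $G-G'$ does not meet $J^+(x)$, then
$$
\Phi_G(x)=U^{-1}\Phi_{G'}(x)\,U,\qquad U=S(G')^{-1}S(G). \tag{3}
$$

We fix a real $\kappa\in C_0^\infty(\mathscr D)$ equal to $1$ near $o$, and write $\Phi_{\rm I}=\Phi_\kappa$. Near $o$, these are the interacting fields of [1, §3.2], up to a unitary conjugation.

### 2.2 States

A **smooth functional** is a formal series $\omega=\sum\lambda^j\omega^{(j)}$ of linear functionals on $\mathscr W$ that is given by smooth functions
$$
w_p(x_1,\dots,x_p)=\omega\big(:\!\phi(x_1)\cdots\phi(x_p)\!:\big),\qquad p\ge0.
$$
Hadamard states are of this kind [19]. Positivity plays no role in the proof of convergence.

The functions obtained by normal ordering with $\Omega$ instead of $H$ solve the Klein–Gordon equation in each variable. They are related to the $w_p$ by a triangular transformation with analytic coefficients. Hence $\omega$ is determined by the Cauchy data of the $w_p$ on $\Sigma^p$, and any smooth symmetric data may be prescribed.

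Let $\Gamma_n$ be the set of non-zero $(\eta_1,\dots,\eta_n)$ whose first non-zero entry lies in $V^+$ and whose last non-zero entry lies in $V^-$.

**Definition.** A smooth functional is **analytic at $o$** if for each $j$ there is a neighborhood of $o$ over which, for all $n$,
$$
\mathrm{WF}_A\Big(\omega\big(\phi_{\rm I}(x_1)\cdots\phi_{\rm I}(x_n)\big)^{(j)}\Big)\subset\Gamma_n. \tag{4}
$$

This is implied by the analytic microlocal spectrum condition of [16]. An ordering condition of the same type is used in [17]. Nothing is assumed about composite fields or time-ordered products in the state.

### 2.3 The convergence theorem

Fix a perturbative order $k$. We compute in the ring $\Lambda=\mathbb C[\lambda]/(\lambda^{k+1})$, and $|\cdot|$ denotes the largest modulus of a coefficient. Let $\mathscr V_\Delta$ be the $\Lambda$-module spanned by the fields $\Phi_{\rm I}(o)$ with $[\Phi]\le\Delta$, including the identity. We regard its elements as linear functions of $\omega$.

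A *label* $C$ is an unordered tuple $\alpha=(\alpha_1,\dots,\alpha_p)$ of multi-indices, each with at most one time derivative. Its *degree* is $p\geq0$ and its dimension is $[C]=p+|\alpha|$. We put
$$
\partial_Cw=\partial^\alpha w_p(o,\dots,o)/\alpha!\,.
$$

Let $\Pi(x)=\Phi_{1,\rm I}(x_1)\cdots\Phi_{n,\rm I}(x_n)$ be a product of monomials, of total dimension $D$. For a test function $f$ on $B_1^n$, write
$$
\Pi(f_\epsilon)=\epsilon^D\int\Pi(\epsilon\xi)f(\xi)\,d\xi.
$$
A configuration is *spacelike* if its points are mutually spacelike. For $\xi$, this refers to the Minkowski metric of the tangent space.

**Theorem 1.** *For each $k$ and $\Pi$ there is an integer $L$ such that the following hold modulo $\lambda^{k+1}$.*

*(a) For spacelike $\xi\in B_1^n$ there are fields $Z_{\Delta,l}(\xi)\in\mathscr V_\Delta$ such that, for every smooth functional,*
$$
\epsilon^D\,\omega\big(\Pi(\epsilon\xi)\big)\sim\sum_{\Delta\ge0}\sum_{l=0}^L\epsilon^\Delta\log^l\!\epsilon\ \ \omega\big(Z_{\Delta,l}(\xi)\big). \tag{5}
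$$
*Let $\omega$ be analytic at $o$, and let $Q$ be a compact set of spacelike configurations. Then there is a constant $c$ such that $|\omega(Z_{\Delta,l}(\xi))|\le c^{\Delta+1}$ on $Q$, and (5) is an equality for $\xi\in Q$ and $0<\epsilon<1/c$.*

*(b) There are fields $\mathcal O_C$, independent of $\Pi$, such that those with $[C]\le\Delta$ form a basis of $\mathscr V_\Delta$. There are also state-independent distributions $\mathcal C^C$ near $(o,\dots,o)$ with the following property. For each $\omega$ analytic at $o$, there is a neighborhood $\mathscr U$ of $o$ such that*
$$
\omega\big(\Pi(x)\big)=\sum_C\mathcal C^C(x)\,\omega(\mathcal O_C). \tag{6}
$$
*The series converges absolutely at every spacelike configuration in $\mathscr U^n$, and after smearing with any test function on $\mathscr U^n$.*

*More precisely, there are an integer $q$ and a constant $c=c(\omega)$ such that, for $N\ge q$ and $\epsilon<1/c$,*
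$$
\Big|\omega(\Pi(f_\epsilon))-\sum_{[C]<N}\mathcal C^C(f_\epsilon)\,\omega(\mathcal O_C)\Big|\le(c\epsilon)^N(1+|\log\epsilon|)^L\,\|f\|_{C^q}. \tag{7}
$$
*For fixed $N\ge q$, the left side is $O(\epsilon^N|\log\epsilon|^L)$ for every smooth functional.*

Part (a) involves no choice of basis. Since asymptotic expansions are unique, (5) is the OPE of [4] with its coefficients expanded in curvature and mass. The basis in part (b) is defined by point splitting in section 3.5. Some choice of basis is to be expected, because the fields of each dimension carry new, arbitrary renormalization constants.

It follows that two analytic states with the same expectation values at $o$ have, at each order, the same correlation functions near $o$.

## 3. Proof of convergence

### 3.1 Tame families

A *family* is a collection of objects, each of which carries a positive integer $N$, its *level*. Many members may have the same level. Families occurring in the same formula are indexed by the same set.

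A family of smooth functions $u$ on $X$ is **tame** if, for every compact $Q\subset X$ and every integer $K$, there is a constant $c$ such that
$$
|\partial^\alpha u|\le c^N\alpha!\qquad\text{on }Q,\text{ for }|\alpha|\le KN.
$$
Sums, products, derivatives and compositions with analytic maps preserve tameness. Two special cases are important:

- A single function, repeated at every level, is tame exactly when it is analytic.
- A family confined to one level is tame exactly when it is bounded in $C^\infty$.

Thus each result about tame families includes a result about ordinary smooth functions. The advantage of tameness over analyticity is that tame cutoff functions exist at all levels. They are constructed in the appendix, where we also define *moderate* families of distributions and their wave front sets.

### 3.2 Changing the cutoff

A *temporal cutoff of thickness $a$* is a real function $\theta(x^0)$ that vanishes for $x^0\le-a$ and equals $1$ for $x^0\ge-a'$, where $0<a'<a$. In a family, $a$ and $a'$ are fixed. Define
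$$
\omega^\theta(A)=\omega(U^{-1}AU),\qquad U=S(\theta\kappa)^{-1}S(\kappa),
$$
and let $w_p^\theta$ be the associated functions. By (3),
$$
\omega(\Pi(x))=\omega^\theta\big(\Phi_{1,\theta\kappa}(x_1)\cdots\Phi_{n,\theta\kappa}(x_n)\big)\qquad\text{if all }x_i^0>-a'. \tag{8}
$$
Now let $\theta$ depend on a parameter $\tau$. Since $S^{-1}\dot S=i\lambda\int\dot\theta\kappa\,(\phi^4)_{\theta\kappa}$, we have
$$
\frac{d}{d\tau}w_p^\theta(x)=i\lambda\,\omega^\theta\Big(\Big[\int\dot\theta\kappa\,(\phi^4)_{\theta\kappa}\,,\ :\!\phi(x_1)\cdots\phi(x_p)\!:\Big]\Big). \tag{9}
$$

**Localization.** Suppose that all $x_i\in B_r$, that $a\le r$, and that $\kappa=1$ on $B_{10r}$. Then only interaction vertices in $B_{9r}$ contribute to the right sides of (8) and (9).

Indeed, in (8) the vertices lie in the past of some $x_i$ and have $y^0\ge-r$, so they lie in $B_{5r}$. In (9), the field $(\phi^4)_{\theta\kappa}(z)$ with $z\in\operatorname{supp}\dot\theta$ is supported within distance $2r$ of $z$. It commutes with the normal product unless its support meets $B_{5r}$.

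We may therefore replace $\kappa$ in these expressions by a tame family $\psi\in C_0^\infty(B_{10r})$ equal to $1$ on $B_{9r}$. We do so from now on.

**Rescaling.** Let $g_\epsilon=g_{\mu\nu}(\epsilon x)\,dx^\mu dx^\nu$. On any fixed ball this family is analytic for small $|\epsilon|$, and $g_0$ is flat. Consider the theory with metric $\mu^2g_\epsilon$ and mass $\epsilon m/\mu$. For $\mu=\epsilon>0$, it is the pull-back of the original theory under $x\mapsto\epsilon x$.

Given smooth symmetric functions $b=(b_p)$, let $\langle\cdot\rangle_b$ be the linear functional that assigns $\mu^{-p}b_p$ to the $p$-fold normal product. No field equation is required of $b$. If $\Pi$ contains $p_0$ factors of $\phi$, set
$$
\begin{aligned}
\mathsf P(\epsilon,\mu)[b](x)&=\mu^{p_0}\big\langle\Phi_{1,G}(x_1)\cdots\Phi_{n,G}(x_n)\big\rangle_b\,,\\
\mathsf R_p(\epsilon,\mu)[b](x)&=i\lambda\,\mu^p\Big\langle\Big[\int h\,(\phi^4)_G\,,\ :\!\phi(x_1)\cdots\phi(x_p)\!:\Big]\Big\rangle_b\,.
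\end{aligned}
$$
By (T2), and because $\lambda$ is dimensionless, both are polynomials in $\log\mu$ at each order. At order $\lambda^j$ they involve only $b_{p'}$ with $p'\le p_0+4j$ and $p'\le p+4j$, respectively.

**Lemma 2.** *Let $G$, $h$ and $b$ be tame families, with $G$ and $h$ supported in a fixed compact set. Let $v(\epsilon,x)$ be the coefficient of $\lambda^j\log^l\mu$ in $\mathsf R_p$ or in $\mathsf P$.*

1. *For $\mathsf R_p$, the family $v$ is tame in $(\epsilon,x)$.*
2. *For $\mathsf P$, it is moderate, and every covector $(\rho,\eta)$ in its wave front set has $\eta\in\Gamma_n$.*
3. *For $\mathsf P$, it is tame on the set where $x$ is spacelike for $g_\epsilon$.*

*The same statements hold for the original metric, without the parameter.*

*Proof.* The coefficients of a polynomial are linear combinations of finitely many of its values, so we may fix $\mu$.

The expression is a sum of ordered products of *blocks*. A block is a time-ordered product, an anti-time-ordered product, or the normal product in $\mathsf R_p$. A block of the first two kinds contains at most one external point $x_i$, and its other points are interaction vertices $y$. Wick's theorem gives finitely many terms of the form
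$$
\int\mathcal K(\epsilon,x,y)\,F(\epsilon,x,y)\,dy.
$$
Here $F$ is tame, with compact support in $y$. The fixed distribution $\mathcal K$ is a product of one $t$ or $\bar t$ for each block of the first two kinds, and of derivatives of $H$ for the contractions between different blocks.

Choose, for each factor, either zero or a covector in its analytic wave front set, and suppose the choices are not all zero. The product exists if the sum of the choices can never vanish, and $\mathrm{WF}_A(\mathcal K)$ is then contained in the set of such sums [20, Theorems 8.5.1–8.5.3]. Suppose that a sum vanishes at all interaction vertices.

Call a block *active* if its factor $t$, or a contraction attached to it, contributes a non-zero covector. By (T3), every non-zero contribution has a non-zero spacetime part. Consider the leftmost active block. Its contributing contractions all go to the right, so they add elements of $\bar V^+$ at its points. Suppose it is a time-ordered or anti-time-ordered block.

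- If its factor $t$ contributes, then the covectors of $t$ at the interaction vertices lie in $\bar V^-$. By (2), the block has an external point, and the total covector there lies in $V^+$.
- If $t$ does not contribute, then the contractions can contribute only at an external point. Again the total covector there lies in $V^+$.

External points further to the left carry the zero covector. The same argument applies to the rightmost active block, with $V^-$ in place of $V^+$.

For $\mathsf P$, this shows that $\eta\in\Gamma_n$. For $\mathsf R_p$, the normal product is the only block with external points, so it would be the only active block. This is impossible, since it can be active only through a contraction with another block.

In particular the products exist, and they can be restricted to fixed $\epsilon$. Statements 1 and 2 now follow from Lemma 8.

At spacelike configurations, $v$ does not depend on the order of the fields. A covector in its wave front set would therefore satisfy the condition defining $\Gamma_n$ for every ordering. A non-zero entry can be placed either first or last, so there is no such covector. Lemma 8 gives statement 3. ∎

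The argument for $\mathsf R_p$ also applies to $U^{-1}:\!\phi(x_1)\cdots\phi(x_p)\!:U$, and to conjugation by $U^{-1}$. Hence $\omega\mapsto\omega^\theta$ is a bijection of the smooth functionals.

At a single level, the proof shows that $\mathsf P$, smeared in $x$ with a test function $f$, is bounded on bounded sets of $G$, $b$ and $f$. It is polynomial in $G$ and linear in $b$ and $f$, so it is continuous. For some $q$ and $L$, therefore,
$$
|\mathsf P(\epsilon,\epsilon)[b](f)|\le c\,(1+|\log\epsilon|)^L\,\|f\|_{C^q}\,(1+\|G\|_{C^q})^k\,\|b\|_{C^q}. \tag{10}
$$
The same estimate holds without smearing at spacelike points, with $c$ and $q$ locally uniform. The map $\mathsf R_p$ obeys similar estimates at all points.

### 3.3 Analytic states are tame

Say that $\omega$ has **property $(A_j)$** if there are $r,a>0$ such that the families $w_p^{\theta,(j)}$ are tame on $B_r^p$, for all $p$ and for every tame family of temporal cutoffs of thickness at most $a$.

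**Proposition 3.** *A smooth functional is analytic at $o$ if and only if it has property $(A_j)$ for every $j$.*

*Proof.* Apply (8) to $n$ copies of $\phi$. At order $\lambda^j$, for $x_i^0>-a'$, we obtain
$$
\omega\big(\phi_{\rm I}(x_1)\cdots\phi_{\rm I}(x_n)\big)^{(j)}=w_n^{\theta,(j)}(x)+Y(x). \tag{11}
$$
The terms in $Y$ are of the kind treated in Lemma 2. They involve the $w_p^{\theta,(i)}$ with $i<j$, and the $w_p^{\theta,(j)}$ with $p<n$. The latter are evaluated only at external points.

Suppose $\omega$ is analytic at $o$, and that $(A_i)$ holds for $i<j$. Choose $r$ so small that the lower orders are tame on $B_{10r}$ and that (4) holds on $B_r$. Choose $a\le r$ sufficiently small.

We use induction on $n$, working on $B_r\cap\{x^0>-a'\}$. By Lemma 2, $Y$ is moderate with wave front set in $\Gamma_n$. The left side of (11) does not depend on $\theta$, and it has the same property by (4) and Lemma 8. Hence so does $w_n^{\theta,(j)}$. But this function is symmetric, so its wave front set is empty and it is tame. In particular its Cauchy data on $\Sigma\cap B_r$ are tame. Lemma 9 gives $(A_j)$, with radius $r/3$.

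Conversely, suppose $(A_i)$ holds for $i\le j$. Take a sufficiently thin family of cutoffs containing all levels. Near $o$, the right side of (11) has wave front set in $\Gamma_n$. Lemma 8 gives (4). ∎

### 3.4 The scale equation

Fix a tame sequence $\theta_N$ of cutoffs that vanish for $x^0\le-2$ and equal $1$ for $x^0\ge-1$. At level $N$, set $\theta_{N,\epsilon}(x^0)=\theta_N(x^0/\epsilon)$ and
$$
u_p(\epsilon,x)=\epsilon^p\,w_p^{\theta_{N,\epsilon}}(\epsilon x).
$$
Equations (8) and (9) become
$$
\epsilon^D\omega(\Pi(\epsilon\xi))=\mathsf P(\epsilon,\epsilon)[u(\epsilon)](\xi),\qquad\xi\in B_1^n, \tag{12}
$$
$$
\big(\epsilon\partial_\epsilon-x\cdot\partial_x-p\big)u_p=\mathsf R_p(\epsilon,\epsilon)[u(\epsilon)]. \tag{13}
$$
Here $G=\theta_N\psi$ and $h=-x^0\theta_N'\psi$. The right side of (13) carries a factor $\lambda$, so the equation can be solved order by order.

Let $r_j=2\cdot10^{k+1-j}$. A family of smooth functionals is **tame at scale $\epsilon_0$** if $u_p^{(j)}(\epsilon_0)$ is tame on $B_{r_j}^p$ for all $p$ and all $j\le k$. A single smooth functional at a single level is an example. By Proposition 3, so is an analytic functional repeated at every level, for all sufficiently small $\epsilon_0$.

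We say that a family $u(\epsilon,x)$, $0<\epsilon\le\epsilon_0$, has a **tame expansion** if, for some $L$ and every $M\geq0$,
$$
u=\sum_{\Delta<M}\sum_{l\le L}\epsilon^\Delta\log^l\!\epsilon\ u_{\Delta,l}(x)+u_{\ge M}(\epsilon,x),
$$
with the following bounds. For every $K$, the functions
$$
u_{M,l}\qquad\text{and}\qquad\epsilon^{-M}(1+|\log\epsilon|)^{-L}\,u_{\ge M}(\epsilon,\cdot)
$$
must form tame families in $x$, where $\epsilon$ and $M\le KN$ are treated as further indices.

**Proposition 4.** *Let a family be tame at scale $\epsilon_0$. Then $u_p^{(j)}$ has a tame expansion on $B_{r_j}^p$. The function (12) has a tame expansion near any compact set of configurations that are spacelike for all $g_\epsilon$ with $0\le\epsilon\le\epsilon_0$.*

*Proof.* We use induction on $j$. On $B_{r_j}^p$, the right side of (13) involves finitely many lower-order functions on $B_{10r_j}=B_{r_{j-1}}$. It has a tame expansion by Lemma 2 and the first part of Lemma 10. The second part of Lemma 10 then gives the expansion of $u_p^{(j)}$.

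For (12), all vertices lie in $B_{20}=B_{r_k}$. The claim follows from statement 3 of Lemma 2 and the first part of Lemma 10. ∎

We next identify the coefficients with local fields. By the Wick expansion with one factor, there is an element $\Phi_C\in\mathscr V_{[C]}$ with $\omega(\Phi_C)=\partial_Cw+O(\lambda)$. It is obtained from the corresponding monomial by subtracting fields of lower degree.

**Lemma 5.** *Suppose $\omega(\Phi_C)=0$ for all $[C]\le\Delta$. Then all terms of order at most $\Delta$ in the expansion of $u$ vanish.*

*Proof.* We work at one level, and write $\approx$ for equality up to $O(\epsilon^{\Delta+1})$ times a power of $\log\epsilon$, in $C^\infty$. Suppose $u^{(i)}\approx0$ for $i<j$. Then the right side of (13) is $\approx0$ at order $j$. By Lemma 10,
$$
u_p^{(j)}\approx\sum_{s\le\Delta}\epsilon^s\,Y_{p,s}(x),
$$
where $Y_{p,s}$ is a homogeneous polynomial of degree $s-p$. Suppose some $Y_{p,s}$ is non-zero, and take $s$ minimal.

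Changing from $H$-ordering to $\Omega$-ordering adds terms containing a factor $\epsilon^2(\Omega-H)(\epsilon x,\epsilon x')$. These are of higher order in $\epsilon$. The field equation therefore shows that $Y_{p,s}$ solves the flat wave equation in each variable.

Now apply (12), with $n=1$, to the monomials that make up $\Phi_C$ for $[C]=s$. Since the lower orders are $\approx0$, we get
$$
0=\epsilon^s\omega(\Phi_C)^{(j)}\approx\epsilon^s\,\partial_CY_{\cdot,s}.
$$
Thus $Y_{p,s}$ has vanishing Cauchy data, so it is zero. This is a contradiction. ∎

The map $\omega\mapsto(\omega(\Phi_C))_{[C]\le\Delta}$ is $\Lambda$-linear. It is onto modulo $\lambda$, because the Cauchy data are arbitrary, and so it is onto. Lemma 5 therefore has the following consequence.

**(L)** Any $\Lambda$-linear function of $\omega$ that depends only on the terms of order at most $\Delta$ in the expansion of $u$ is a unique combination of the $\Phi_C$ with $[C]\le\Delta$.

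By (12), this applies to every field of dimension at most $\Delta$. So these $\Phi_C$ form a basis of $\mathscr V_\Delta$.

*Proof of Theorem 1(a).* Proposition 4, at one level, gives the asymptotic expansion (5). By (L), its coefficients lie in $\mathscr V_\Delta$.

Let $\omega$ be analytic at $o$. Choose $\epsilon_0$ so small that $\omega$ is tame at scale $\epsilon_0$, and that $Q$ is spacelike for all $g_\epsilon$ with $\epsilon\le\epsilon_0$. The left side of (12) does not depend on the level, and so neither do its expansion coefficients. Taking $N=\Delta+1$ bounds the coefficients by $c^{\Delta+1}$. Taking $M=N$ bounds the remainder by $(c\epsilon)^N(1+|\log\epsilon|)^L$. This tends to zero as $N\to\infty$ when $c\epsilon<1$. ∎

### 3.5 The sum over composite fields

**A basis from point splitting.** For each $p$, fix a configuration $\xi^{(p)}$ of $p$ distinct points in $\Sigma\cap B_1$. Define
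$$
\mathcal N_p(x)=\sum_{I}\ \prod_{(i,j)\in I}\big(-H(x_i,x_j)\big)\prod_{i\notin I}\phi_{\rm I}(x_i),
$$
where $I$ runs over sets of disjoint pairs. At spacelike points, $\epsilon^2H(\epsilon\xi,\epsilon\xi')$ is analytic apart from an explicit $\log\epsilon$ with an analytic coefficient. So $\epsilon^p\omega(\mathcal N_p(\epsilon\xi))$ has a tame expansion near $\xi^{(p)}$.

For a label $C=\alpha$ of degree $p$, take the coefficient of $\epsilon^{[C]}\log^0\epsilon$ in this expansion. Apply $\partial_\xi^\alpha/\alpha!$ at $\xi^{(p)}$, and call the result $\omega(\mathcal O_C)$. This definition does not involve $\theta_N$.

By (L), $\mathcal O_C\in\mathscr V_{[C]}$. At order $\lambda^0$, the coefficient in question is the homogeneous Taylor polynomial of $w_p$ of degree $|\alpha|$. Hence $\mathcal O_C=\Phi_C+O(\lambda)$, and the $\mathcal O_C$ form a basis. For any tame family of functionals, Proposition 4 gives
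$$
|\omega(\mathcal O_C)|\le c^N\qquad\text{for }[C]\le N\text{ and }C\text{ of bounded degree}. \tag{14}
$$

**Test functionals.** Fix a small scale $\epsilon_1$. For $[C]\le N$, define $\omega_{N,C}$ by prescribing the Cauchy data of $w^{\theta_{N,\epsilon_1}}$. In the degree of $C$, take the data of the polynomial obtained by summing $x^\alpha$ over the distinct orderings of $\alpha$. In all other degrees, take zero. Then
$$
\omega_{N,C}(\mathcal O_{C'})=\delta_{CC'}+O(\lambda).
$$
By Lemma 9, the $\omega_{N,C}$ of bounded degree form a family that is tame at scale $\epsilon_1$.

They remain tame if $\theta_{N+1}$ is used at level $N$ in place of $\theta_N$. To see this, integrate (9) along the segment between the two cutoffs, and apply Lemma 2 inductively in $j$.

Say that a family of fields $A$ has *bounded degree* if, for some fixed $p_1$, we have $\omega(A)=0$ whenever $w_p=0$ for all $p\le p_1$. Each of our operations raises this bound by at most $4k$.

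**Lemma 6.** *Let $A\in\mathscr V_N$ be a family of bounded degree, with $|\omega_{N,C}(A)|\le c^N$. Then $A=\sum z^C\mathcal O_C$ with $|z^C|\le c'^N$, and only labels of bounded degree occur.*

*Proof.* Suppose all the $z^C$ are divisible by $\lambda^i$. The coefficient of $\lambda^i$ in $\omega_{N,C}(A)$ is then $z^{C,(i)}$. These numbers are therefore bounded by $c^N$, and they vanish for large degree.

The number of labels of bounded degree with $[C]\le N$ is polynomial in $N$. By (14), the family $A-\lambda^i\sum z^{C,(i)}\mathcal O_C$ again satisfies the hypotheses, and its coefficients are divisible by $\lambda^{i+1}$. The process ends after $k+1$ steps. ∎

*Proof of Theorem 1(b).* Let $f$ be a test function on $B_1^n$, or a delta function at a point $\xi\in B_1^n$ for which $\epsilon\xi$ is spacelike. Using the cutoff $\theta_N$, define
$$
\omega\big(A_N(\epsilon,f)\big)=\mathsf P(\epsilon,\epsilon)\Big[\sum_{\Delta<N}\sum_l\epsilon^\Delta\log^l\!\epsilon\ u_{\Delta,l}\Big](f).
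$$
By (L), $A_N\in\mathscr V_{N-1}$. Write $A_N=\sum\mathcal C_N^C\,\mathcal O_C$, so that $\mathcal C_N^C=0$ for $N\le[C]$.

For any tame family of functionals, (10), (12) and Proposition 4 give
$$
\big|\omega(\Pi(f_\epsilon))-\omega(A_N)\big|\le\beta\,(c\epsilon)^N,\qquad N\ge q. \tag{15}
$$
Here $c$ depends only on the family, while $\beta$ and $q$ depend only on $(\epsilon,f)$. Indeed, for $N\geq q$, tameness with $K=1$ bounds the $C^q$ norms in (10) by $q!$ times a power $c^N$, with $c$ independent of $q$. For test functions, $q$ is fixed and $\beta=\mathrm{const}\,(1+|\log\epsilon|)^L\|f\|_{C^q}$. For delta functions, $\beta$ and $q$ are locally uniform in $\xi$.

Apply (15) to the test functionals, once with $\theta_N$ and once with $\theta_{N+1}$. The fields $(A_{N+1}-A_N)/(\beta\epsilon^N)$, for all $(\epsilon,f)$ and all $N\ge q$, then form a single family satisfying the hypotheses of Lemma 6. Hence
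$$
|\mathcal C^C_{N+1}-\mathcal C^C_N|\le\beta\,(c_1\epsilon)^N,
$$
with $c_1$ independent of $\epsilon$ and $f$. For $\epsilon\le\min(\epsilon_1,1/2c_1)$, the limits $\mathcal C^C(f_\epsilon)=\lim_N\mathcal C_N^C$ therefore exist, and
$$
|\mathcal C^C(f_\epsilon)-\mathcal C_N^C|\le2\beta\,(c_1\epsilon)^N,\qquad N\ge q. \tag{16}
$$

Suppose $(\epsilon,f)$ and $(\epsilon',f')$, with $\epsilon\le\epsilon'$, describe the same smearing in spacetime. By (15) and Lemma 6, their coefficients $\mathcal C^C_N$ differ by $O((c_1\epsilon')^N)$, after enlarging $c_1$. So the limits agree. They define distributions $\mathcal C^C$ on a fixed neighborhood of $(o,\dots,o)$. At spacelike configurations the convergence is locally uniform, so these distributions are continuous functions there.

Now let $\omega$ be analytic at $o$. By (14), $|\omega(\mathcal O_C)|\le c_2^{[C]+1}$ for all the labels that occur. Taking $N=[C]$ in (16) gives $|\mathcal C^C(f_\epsilon)|\le2\beta(c_1\epsilon)^{[C]}$ for $[C]\ge q$. The series (6) therefore converges absolutely when $c_1c_2\epsilon<1$. Moreover,
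$$
\sum_{[C]<N}|\mathcal C^C(f_\epsilon)-\mathcal C_N^C|\,|\omega(\mathcal O_C)|\le\beta\,(c_3\epsilon)^N.
$$
Together with (15), this proves (7) and (6), with $\mathscr U=B_\epsilon$ for a small $\epsilon$ independent of $f$. Finally, (15) and (16) at one level $N$ give the assertion about smooth functionals. ∎

## 4. Analytic states near a point

We check that the hypothesis of Theorem 1 can be met near any point of any analytic spacetime. Take $\kappa$ with support so small that its causal complement in $\mathscr D$ has non-empty interior. Positivity is meant in the sense of formal power series [22]: $\omega(A^*A)$ is the squared modulus of a formal series.

**Proposition 7.** *There is a normalized hermitian functional that is analytic at $o$ and positive on the algebra of interacting fields near $o$.*

*Proof.* Start with the quasi-free state determined by $\Omega$. It has property $(A_0)$. Suppose that a hermitian $\omega$ has property $(A_i)$ for $i<j$. We correct it at order $j$.

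For small $r$ and $a$, equation (9) and Lemma 2 show that $w_p^{\theta,(j)}-w_p^{\theta',(j)}$ is tame on $B_r^p$ for any two tame families of thickness at most $a$. So it suffices to achieve tameness for one sequence $\theta_N$.

For $p\geq1$, take the Cauchy data of $w_p^{\theta_{N+1},(j)}-w_p^{\theta_N,(j)}$. Multiply them in each variable by a tame cutoff supported in $B_r$ and equal to $1$ on $B_{r/2}$. This gives a real, symmetric, tame sequence $d_N$ on $\mathbb R^\nu$, $\nu=3p$, with fixed compact support. Thus
$$
|\hat d_M(\eta)|\le c^M\min\big(1,(M/|\eta|)^M\big).
$$
Put $\gamma=e^2c$, and split $d_M=d_M^{<}+d_M^{>}$ at the frequency $|\eta|=\gamma M$. Using $s^n\le n!\,e^s$, we find
$$
|\partial^\alpha d_M^<|\le c'^M|\alpha|!\quad\text{for all }\alpha,
$$
$$
|\partial^\alpha d_M^>|\le c'e^{-M}\gamma^{|\alpha|}(|\alpha|+\nu)!\quad\text{for }M>|\alpha|+\nu.
$$
Hence $\sum_Md_M^>$ is smooth, and the sequence $\sum_{M<N}d_M^<$ is tame. The sequence $\sum_{M\ge N}d_M^>$ is tame as well. For derivatives of order at most $KN$, use the second bound when $M\ge(K+\nu+1)N$, and use $d_M^>=d_M-d_M^<$ for the remaining $M$.

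Subtract from $\omega$ the functional $\lambda^jv$, where $v(\mathbf 1)=0$ and the Cauchy data of $v$ in degree $p\ge1$ are those of $w_p^{\theta_1,(j)}$ plus $\sum_Md_M^>$. On $B_{r/2}$, the new Cauchy data of $w_p^{\theta_N,(j)}$ are
$$
\sum_{M<N}d_M^<-\sum_{M\ge N}d_M^>.
$$
They are tame, so Lemma 9 gives $(A_j)$. Hermiticity, normalization and the lower orders are unchanged. By Proposition 3, the resulting formal series is analytic at $o$.

For positivity, let $A=\lambda^iA_i+\cdots$ with $A_i\ne0$. Then $A_i$ is localized in $\operatorname{supp}\kappa$. The GNS vector of $\omega^{(0)}$ is cyclic for the fields in any open set [16], and so it is separating for elements localized in $\operatorname{supp}\kappa$. The representation of $\mathscr W$ is faithful, since repeated commutators with $\phi$ turn any non-zero element into a non-zero multiple of the identity. Thus $\omega^{(0)}(A_i^*A_i)>0$. The real series $\omega(A^*A)$ starts with a positive coefficient at even order, so it is a square. ∎

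## 5. Open issues

The theorem concerns each perturbative order separately. We have not controlled the dependence of the radius of convergence on the order, and we claim nothing about the sum over powers of $\lambda$. The radius also depends on the state. The Euclidean theorems [6, 7] give convergence at arbitrary finite distances in flat space, and we do not obtain such a global statement.

The fields $\mathcal O_C$ are defined using a frame at $o$. It would be useful to find a basis of tensor fields with the same bounds. Part (a) is unaffected by this question. Extensions to gauge fields, and to convergence of the associativity relations among the coefficients, also remain to be given.

## Appendix A. Tame families and wave front sets

**Cutoffs.** Take the infinite convolution of the normalized characteristic functions of intervals of lengths
$$
\delta\min(1/N,\,N/i^2),\qquad i=1,2,\dots
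$$
The lengths add up to at most $2\delta$. Convolve a characteristic function with this mollifier. For $s\le KN$, the $s$-th derivative of the result is bounded by
$$
(2K^2N/\delta)^s\le s!\,e^{2K^2N/\delta};
$$
compare [20, Theorem 1.3.5]. Tensor products of the mollifier give tame cutoffs and partitions of unity in any dimension. A further convolution with a fixed bump function makes them bounded in $C^\infty$.

**Wave front sets.** A family of distributions $v$ is **moderate** if, on each compact set, $|v(f)|\le c^N\|f\|_{C^q}$ for fixed $c$ and $q$.

A point $(x_0,\eta_0)$ lies outside the **wave front set** of $v$ if there are a neighborhood of $x_0$ and a conic neighborhood $\Gamma$ of $\eta_0$ with the following property. For every tame family $\chi$ supported in a compact subset of that neighborhood, and for every $K$, there is a $c$ such that
$$
|\widehat{\chi v}(\eta)|\le c^N(N/|\eta|)^{KN},\qquad\eta\in\Gamma. \tag{17}
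$$
The next lemma adapts the arguments of [20, §§8.4–8.5] to families.

**Lemma 8.**

1. *Let $\mathcal K(x,y)$ be a distribution, and let $F(x,y)$ be tame, with support in $y$ contained in a fixed compact set $Y_0$. Then $v=\int\mathcal KF\,dy$ is moderate. If $(x,\eta)$ is in its wave front set, then $(x,y;\eta,0)\in\mathrm{WF}_A(\mathcal K)$ for some $y\in Y_0$.*
2. *A moderate family with empty wave front set is tame.*
3. *For a single distribution repeated at every level, the wave front set is $\mathrm{WF}_A$.*

*Proof.* (1) Moderateness holds because $\mathcal K$ has locally finite order. Suppose $(x_0,y;\eta_0,0)\notin\mathrm{WF}_A(\mathcal K)$ for all $y\in Y_0$. By a finite tame partition of unity, we may work near one point $y$.

By the definition of $\mathrm{WF}_A$ [20, Definition 8.4.3], there is a bounded sequence of compactly supported distributions $\mathcal K_M$, equal to $\mathcal K$ near $(x_0,y)$, such that
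$$
|\hat{\mathcal K}_M(\zeta)|\le c\,(cM/|\zeta|)^M
$$
in a conic neighborhood of $(\eta_0,0)$. Boundedness gives $|\hat{\mathcal K}_M(\zeta)|\le c(1+|\zeta|)^q$ everywhere. Take $M=KN$. Up to a constant factor,
$$
\widehat{\chi v}(\eta)=\int\widehat{\chi F}(\zeta)\,\hat{\mathcal K}_M\big((\eta,0)-\zeta\big)\,d\zeta.
$$
Let $\eta$ lie in a small cone around $\eta_0$, and let $\delta$ be small. On $|\zeta|\le\delta|\eta|$, use the decay of $\hat{\mathcal K}_M$ and the bound $\|\widehat{\chi F}\|_{L^1}\le c^N$. On $|\zeta|>\delta|\eta|$, use the polynomial bound and
$$
|\widehat{\chi F}(\zeta)|\le c^NN^s(1+|\zeta|)^{-s},\qquad s=KN+q+\nu+1,
$$
where $\nu$ is the total number of variables. Both regions satisfy (17).

(2) Finitely many cones cover all directions. So (17) holds for all $\eta$, with a tame cutoff $\chi$ equal to $1$ near $x_0$. Moderateness gives $|\widehat{\chi v}(\eta)|\le c^N(1+|\eta|)^q$. Split the Fourier inversion integral at $|\eta|=N$, and use (17) with $K+\nu+1$ in place of $K$. This gives $|\partial^\alpha(\chi v)|\le c^NN^{|\alpha|}$ for $|\alpha|\le KN$. Since $N^{|\alpha|}\le e^N|\alpha|!$, the family is tame.

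(3) One inclusion is statement 1 with no variable $y$. For the other, take $K=1$ in (17), with cutoffs $\chi$ that are bounded in $C^\infty$. This is the definition of $\mathrm{WF}_A$. ∎

**Lemma 9.** *Consider a family of smooth functionals. If the Cauchy data of all the $w_p$ are tame on $(\Sigma\cap B_{3r})^p$, then all the $w_p$ are tame on $B_r^p$.*

*Proof.* Since $\Omega-H$ is analytic, we may pass to the $\Omega$-ordered functions. These are given by Green's formula in each variable. Its kernels are the commutator function and its normal derivative, with the second argument restricted to $\Sigma$.

The analytic wave front set of the commutator function consists of pairs of non-zero null covectors. A non-zero null covector has a non-zero restriction to $\Sigma$. So tensor products of these kernels have no covectors of the form $(\eta,0)$.

For $x$ in a compact subset of $B_r$, only data in a compact subset of $B_{3r}$ contribute. Insert a tame cutoff and apply Lemma 8. ∎

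The last lemma is a quantitative version of a standard calculation with Mellin convolutions; compare [21].

**Lemma 10.**

1. *Let $\mathsf T(\epsilon)$ be linear maps that send tame families on $X$ to tame families on $[0,\epsilon_0]\times X'$. If $u$ has a tame expansion, then so does $\mathsf T(\epsilon)u(\epsilon)$.*
2. *Let $X$ be a product of balls centered at $0$, and let $p\ge0$ be an integer. Suppose that*
$$
(\epsilon\partial_\epsilon-x\cdot\partial_x-p)\,u=v,
$$
*that $u(\epsilon_0)$ is tame, and that $v$ has a tame expansion. Then $u$ has a tame expansion. If the expansion of $v$ starts at order $M$, then the terms of $u$ of order $s<M$ are $\epsilon^s$ times homogeneous polynomials of degree $s-p$.*

*Proof.* (1) For $\Delta<M$, expand $\mathsf T(\epsilon)u_{\Delta,l}$ to order $M-\Delta$ by Taylor's formula in $\epsilon$. Tameness bounds both the coefficients and the remainders. For the term $u_{\ge M}(\epsilon)$, treat $\epsilon$ as an index of the family, apply $\mathsf T(\epsilon')$, and then set $\epsilon'=\epsilon$.

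(2) Rescale so that $\epsilon_0=1$. Put $(D_\sigma b)(x)=\sigma^pb(\sigma x)$. Integration along characteristics gives
$$
u(\epsilon)=D_\epsilon u(1)-\int_\epsilon^1D_{\epsilon/\rho}\,v(\rho)\,\frac{d\rho}\rho.
$$
By Taylor's formula,
$$
D_\sigma=\sum_{s<M}\sigma^sE_s+\sigma^M\tilde D_\sigma,
$$
where $E_s$ selects the homogeneous Taylor polynomial of degree $s-p$. The maps $E_s$ and $\tilde D_\sigma$ preserve tameness, uniformly for $\sigma\in[0,1]$ and $M\le KN$. This deals with $D_\epsilon u(1)$.

In the integral, insert this formula and the expansion of $v$ to order $M$. Write $\ell(\epsilon)=(1+|\log\epsilon|)^L$. Four kinds of terms arise.

- $E_s$ with $v_{\Delta,l}$ gives the factor $\epsilon^s\int_\epsilon^1\rho^{\Delta-s}\log^l\!\rho\,d\rho/\rho$. This is a combination of $\epsilon^s$ and of $\epsilon^\Delta\log^{l'}\!\epsilon$ with $l'\le l+1$. Since $\Delta-s$ is an integer, the coefficients are bounded in terms of $L$ alone.

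- $E_s$ with $v_{\ge M}$ gives
$$
\epsilon^s\Big(\int_0^1-\int_0^\epsilon\Big)\rho^{-s}E_sv_{\ge M}(\rho)\,\frac{d\rho}\rho.
$$
Both integrals converge, because $s<M$. The first gives a term of order $s$. The second gives a remainder $O(\epsilon^M\ell(\epsilon))$.

- $\tilde D$ with $v_{\Delta,l}$ gives, after the substitution $\sigma=\epsilon/\rho$,
$$
\epsilon^\Delta\Big(\int_0^1-\int_0^\epsilon\Big)\sigma^{M-\Delta}\log^l(\epsilon/\sigma)\,\tilde D_\sigma v_{\Delta,l}\,\frac{d\sigma}\sigma.
$$
The first integral gives $\epsilon^\Delta$ times a polynomial in $\log\epsilon$. The second gives a remainder $O(\epsilon^M)$.

- $\tilde D$ with $v_{\ge M}$ gives a remainder $O(\epsilon^M\ell(\epsilon)|\log\epsilon|)$.

There are $O(M^2)$ terms, and all the bounds are uniform in the sense of tameness. The coefficients do not depend on $M$, because asymptotic expansions are unique. Hence $u$ has a tame expansion, with $L+1$ in place of $L$. If $v=v_{\ge M}$, only the second and fourth kinds of terms occur, which proves the last assertion. ∎
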